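# Dickson's conjecture with a rational parameter in number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field of degree $n$ which is not a CM field. We prove that every admissible family of polynomials $a_iX+s_iY+c_i$ over $\mathcal O_K$, with $a_i\ne0$ and distinct slopes $s_i/a_i$, takes simultaneous prime values at infinitely many points $(\alpha,d)$ in which $d$ is a *rational* integer. This gives Schinzel's hypothesis for arbitrarily many norm polynomials of degree $n$ in $n+1$ variables. For arbitrary number fields and arbitrary affine maps with non-nested kernels, we prove the corresponding statement up to auxiliary prime factors of bounded norm. As an application, the Brauer–Manin obstruction controls weak approximation when a cyclic norm is equated to a product of such norm forms.

## 1. Introduction

Let $K$ be a number field of degree $n$. We call polynomials $\psi_1,\dots,\psi_k$ over $\mathcal O_K$ *independent* if they have degree one and their linear parts are pairwise linearly independent over $K$. They are *admissible* on a set of points if, for every rational prime $p$, the set contains a point at which all the $\psi_i$ are prime to $p$. Over $\mathbb Q$, Dickson's conjecture for independent polynomials is a theorem.

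**Theorem 1.1** (Green–Tao–Ziegler [GT10, GT12, GTZ12]). *Independent polynomials in $\mathbb Z[X,Y]$ which are admissible on $\mathbb Z^2$ are simultaneously prime, up to sign, at infinitely many points of $\mathbb Z^2$.*

Two results of this kind are known for general number fields. The first extends the work of Green–Tao [GT08] and Tao [Tao06].

**Theorem 1.2** (Kai–Mimura–Munemasa–Seki–Yoshino [KMMSY]). *For distinct $s_1,\dots,s_k\in\mathcal O_K$, there are infinitely many $(\alpha,d)\in\mathcal O_K\times\mathbb N$ such that every $\alpha+s_id$ is a prime element.*

**Theorem 1.3** (Kai [Kai]). *Independent polynomials in $\mathcal O_K[X,Y]$ which are admissible on $\mathcal O_K^2$ are simultaneously prime at infinitely many points of $\mathcal O_K^2$.*

As Kai points out, neither theorem contains the other. Theorem 1.2 uses only $n+1$ integer variables, but it rests on Szemerédi's theorem and is confined to translation-invariant patterns. Theorem 1.3 allows arbitrary coefficients, but needs $2n$ integer variables. The Bateman–Horn conjecture predicts that arbitrary coefficients and a rational parameter can be had together. We prove this for every field which is not CM. (Imaginary quadratic fields count as CM fields.)

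**Theorem 1.4** (Dickson's conjecture with a rational parameter). *Assume that $K$ is not a CM field. Let $\psi_i=a_iX+s_iY+c_i\in\mathcal O_K[X,Y]$, where $1\le i\le k$ and $k\geq 2$, be independent and admissible on $\mathcal O_K\times\mathbb Z$, with all $a_i\neq0$. Then the points $(\alpha,d)\in\mathcal O_K\times\mathbb N$ for which the numbers $|N_{K/\mathbb Q}(\psi_i(\alpha,d))|$ are $k$ distinct rational primes are Zariski dense in $\mathcal O_K\times\mathbb Z\cong\mathbb Z^{n+1}$.*

The polynomials $X$, $X+Y$ and $c-2X-Y$ give a simple example.

**Corollary 1.5.** *If $K$ is not CM, then every $c\in\mathcal O_K$ prime to $2$ is a sum of three prime elements, two of which differ by a positive rational integer.*

The difficulty is as follows. When $d$ is rational, the Cauchy–Schwarz inequality leads to Gowers box norms along *lines* in $\mathcal O_K$. In a box with $Z$ elements, a line has only about $Z^{1/n}$ points. The global Gowers uniformity of prime elements, proved in [Kai], does not control these norms. For imaginary quadratic fields, Green–Sawhney [GS] and Achenjang–Woo [AW] handle functions constant along lines by Type II sums. Their argument restricts a line to the multiples of an ideal, and an ideal of norm larger than $Z^{1/n}$ typically leaves at most one point.

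We therefore do not try to prove uniformity along a prescribed line. Our argument has two parts.

- **[Uniformity part]** In any finite family of directions which does not concentrate on a hyperplane, the prime elements are uniform along most members (Proposition 5.6).
- **[Averaging part]** Dividing all the $\psi_i$ by a unit preserves primality and changes the directions. In a non-CM field, the powers of a suitable unit produce such a family.

Auxiliary primes can replace the units. This works in every field, and even when each $\psi_i$ has its own field, at the cost of one prime factor of bounded norm in each value (Theorem B). Such factors are harmless in the fibration method, and we obtain the following special case of Theorem C.

**Theorem 1.6.** *Let $K_1,\dots,K_k$ $(k\ge2)$ be number fields of degree $n$, and let $\psi_i\colon\mathbb Q^{n+1}\to K_i$ be surjective linear maps with distinct kernels. Let $a\in\mathbb Q^\times$ be a non-square. Then the Brauer–Manin obstruction is the only obstruction to the Hasse principle and to weak approximation on smooth compactifications of*
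$$y^2-az^2=\prod_{i=1}^kN_{K_i/\mathbb Q}(\psi_i(x))\neq0 .$$

This is a case of Colliot-Thélène's conjecture on rationally connected varieties. For $n=1$ it is due to Browning–Matthiesen–Skorobogatov [BMS14]. See [HSW14, Kai, AW] for extensions of that result.

## 2. Main theorems in precise form and outline of the proofs

### 2.1. Main theorems

Let $\kappa_K$ be the residue of $\zeta_K$ at $1$, and let $\varphi_K$ be the totient function of $K$. Put $\Lambda_K(\alpha)=\kappa_K\log|N_{K/\mathbb Q}(\alpha)|$ if $\alpha$ is a prime element, and $\Lambda_K(\alpha)=0$ otherwise. A *convex body* is a compact convex set with non-empty interior. The symbol $\mathbb E$ denotes an average, and $[k]=\{1,\dots,k\}$.

**Definition 2.1.** For $i\in[k]$, let $\mathfrak a_i$ be a non-zero integral ideal of a number field $K_i$ of degree $n_i$. A *system* is a tuple $\Psi=(\psi_i)_{i\in[k]}$ of affine maps $\psi_i\colon\mathbb Z^t\to\mathfrak a_i$ whose linear parts $\dot\psi_i$ have finite cokernels. It is *non-nested* if $k\ge2$ and $\ker\dot\psi_j\not\subseteq\ker\dot\psi_i$ whenever $i\ne j$. For a rational prime $p$, set
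$$g_p(x)=\prod_{i\in[k]}\frac{p^{n_i}}{\varphi_{K_i}(p)}\mathbf 1\bigl[\psi_i(x)\mathfrak a_i^{-1}\text{ is prime to }p\bigr],\qquad \beta_p=\mathbb E_{x\bmod p}\,g_p(x),\qquad \mathfrak S(\Psi)=\prod_p\beta_p .$$

For a non-nested system the product converges by Lemma 3.1, and it is positive if every $\beta_p$ is positive.

Our first theorem gives the Hardy–Littlewood count in almost all unit translates of a region.

**Theorem A** (Averaging over units). *Let $\varepsilon\in\mathcal O_K^\times$ satisfy $\mathbb Q(\varepsilon^j)=K$ for all $j\ge1$. Let $\Psi$ consist of $k\ge2$ independent polynomials in $\mathcal O_K[X_1,\dots,X_e,Y_1,\dots,Y_r]$, each involving at least one of $X_1,\dots,X_e$. Regard $\Psi$ as a system on $\mathcal O_K^e\times\mathbb Z^r\cong\mathbb Z^t$. For a convex body $\Omega\subseteq(K\otimes\mathbb R)^e$, put*
$$\Omega_j=\varepsilon^j\Omega\times[0,\ell_j]^r,\qquad \ell_j=\min_{\sigma\colon K\hookrightarrow\mathbb C}|\sigma(\varepsilon)|^j .$$
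*Then*
$$\lim_{J\to\infty}\limsup_{T\to\infty}\ \mathbb E_{j\in[J]}\Bigl|\mathbb E_{x\in\mathbb Z^t\cap T\Omega_j}\prod_{i\in[k]}\Lambda_K(\psi_i(x))-\mathfrak S(\Psi)\Bigr|=0 .$$

For a general system, let $\mathcal P(M)$ be the set of tuples $\mathbf l=(\mathfrak l_i)_{i\in[k]}$ of prime ideals such that each $\mathfrak a_i\mathfrak l_i$ is principal and the norms $N\mathfrak l_i$ are distinct rational primes in $(M,2M]$. For $\mathbf l\in\mathcal P(M)$, choose generators $\varpi_i$ of $\mathfrak a_i\mathfrak l_i$, and put
$$Z_{\mathbf l}=\{x\in\mathbb Z^t:\psi_i(x)\in\mathfrak a_i\mathfrak l_i\text{ for all }i\}.$$

**Theorem B** (Averaging over auxiliary primes). *For every non-nested system $\Psi$ and every convex body $\Omega\subseteq\mathbb R^t$,*
$$\lim_{M\to\infty}\limsup_{T\to\infty}\ \mathbb E_{\mathbf l\in\mathcal P(M)}\Bigl|\mathbb E_{x\in Z_{\mathbf l}\cap T\Omega}\prod_{i\in[k]}\Lambda_{K_i}\bigl(\psi_i(x)/\varpi_i\bigr)-\mathfrak S(\Psi)\Bigr|=0 .$$

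The auxiliary primes stay bounded as $T\to\infty$. In particular, for a CM field, the values $\psi_i(\alpha,d)$ of Theorem 1.4 are infinitely often all of the form (prime element of bounded norm) $\times$ (prime element).

**Theorem C** (Products of norm forms). *Let $L/F$ be a cyclic extension of number fields and let $c\in F^\times$. Let $K_1,\dots,K_k$ $(k\ge2)$ be finite extensions of $F$. Let $\psi_i\colon F^t\to K_i$ be surjective $F$-linear maps, none of whose kernels contains another. If $X$ is a smooth compactification of*
$$U\colon\quad N_{L/F}(y)=c\prod_{i\in[k]}N_{K_i/F}(\psi_i(x))\ne0,$$
*then $X(F)$ is dense in the Brauer–Manin set $X(\mathbb A_F)^{\mathrm{Br}}$.*

**Remark 2.2.** We do not prove the asymptotic formula in one prescribed region. Nor do we remove the auxiliary primes for CM fields or for general non-nested systems. The argument is qualitative and gives no rate of convergence.

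### 2.2. Ideas of the proofs and organization

**Step 1.** We construct pseudorandom majorants for several fields at once (Section 4). The weight is the truncated divisor sum over ideals from [KMMSY, Section 6]. Theorem 6.2 of that paper is the one-field case of our estimate for non-nested kernels.

**Step 2.** For bounded functions, the concatenation theorem of Tao–Ziegler [TZ16] shows that global uniformity implies uniformity along most directions. We transfer this implication to the prime elements (Section 5). The majorant must be fixed before the number of directions is chosen, so we use it only against products of at most two directional dual functions.

**Step 3.** We give conditions on a finite family of systems under which most members satisfy the Hardy–Littlewood formula up to a small error (Section 6).

**Step 4.** We check these conditions for units and for auxiliary primes (Section 7), and deduce Theorem C (Section 8).

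Concatenation and transference were combined in [TZ18] to study polynomial patterns. Our Cauchy–Schwarz argument follows [GT10, CFZ15]. Averaging over small prime multipliers is familiar from the Daboussi–Kátai criterion for multiplicative functions; see [FH17, Sun] for its use in number fields.

**Notation.** For each field we fix an integral basis. It determines a sup norm $\|\cdot\|$ on $K\otimes\mathbb R$ and a Lebesgue measure for which $\mathcal O_K$ has covolume $1$. We often use the fact that a non-zero polynomial of bounded degree has $O(N^{t-1})$ zeros in $\mathbb Z^t\cap[-N,N]^t$, uniformly in its coefficients.

## 3. Preliminaries on local densities

**Lemma 3.1.** *Let $(\psi_i)_{i\in[k]}$ be a system whose linear parts have pairwise distinct kernels. Let $p$ be large in terms of the linear parts, and let $x$ be uniform modulo $p$. For $\mathfrak p\mid p$, the event $\psi_i(x)\in\mathfrak p\mathfrak a_i$ has probability $1/N\mathfrak p$. Two events with different labels $(i,\mathfrak p)$ occur together with probability at most $p^{-2}$. Consequently $\beta_p=1+O(p^{-2})$, with a constant depending only on $k$ and the $n_i$.*

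*Proof.* For large $p$, each $\dot\psi_i$ maps onto $\mathfrak a_i/p\mathfrak a_i$. This proves the first assertion. It also proves the second when the two indices $i$ agree, or when one of the two primes has degree at least $2$.

In the remaining case, the events are two non-trivial affine equations over $\mathbb F_p$, with indices $i\ne j$. After exchanging $i$ and $j$ if necessary, there is $z\in\mathbb Z^t$ with $\dot\psi_i(z)=0\ne\dot\psi_j(z)$. If $p$ is prime to $\dot\psi_j(z)$, then the first linear part vanishes at $z$ and the second does not. The two linear parts are therefore independent.

The last assertion follows by inclusion–exclusion. ∎

We also need to measure how evenly $\psi_i(x)$ is distributed under the weight $g_p$. Put
$$\sigma_{i,p}(\Psi)=\varphi_{K_i}(p)\ \mathbb E_{x,x'\bmod p}\ g_p(x)g_p(x')\,\mathbf 1[\psi_i(x)\equiv\psi_i(x')\bmod p\mathfrak a_i].$$

**Lemma 3.2.** *If $\Psi$ is non-nested, then $\sigma_{i,p}(\Psi)=1+O(p^{-2})$ for large $p$.*

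*Proof.* For large $p$, the map $\dot\psi_i$ is onto modulo $p$, and its kernel modulo $p$ is the reduction of $\ker\dot\psi_i$. Writing $x'=x+z$, we see that $\sigma_{i,p}$ is the factor $\beta_p$ of the system
$$\psi_j(x)\quad(j\in[k]),\qquad\psi_j(x+z)\quad(j\ne i)$$
on $\mathbb Z^t\oplus\ker\dot\psi_i$. The maps in the second group depend on $z$, because $\Psi$ is non-nested. Hence all the kernels are distinct, and Lemma 3.1 applies. ∎

Our input on the distribution of prime elements is the following quantitative form of Theorem 1.3. The prime powers counted in [Kai] make a negligible contribution.

**Theorem 3.3** ([Kai, Theorem 1.1], in its version for convex bodies). *Let $\Psi$ consist of independent polynomials $\psi_i\in\mathcal O_K[X_1,\dots,X_e]$, and let $\Omega\subseteq(K\otimes\mathbb R)^e$ be a convex body. Then*
$$\lim_{T\to\infty}\mathbb E_{x\in\mathcal O_K^e\cap T\Omega}\prod_i\Lambda_K(\psi_i(x))=\mathfrak S(\Psi).$$

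## 4. A Goldston–Yıldırım type estimate for several fields

**Setting 4.1.** Let $w\geq2$ and $W=\prod_{p\le w}p$. A *reduced residue* is an element $b\in\mathcal O_K$ prime to $W$ whose coordinates lie in $[0,W)$. For such $b$, put
$$\Lambda_b(\alpha)=\frac{\varphi_K(W)}{W^n}\Lambda_K(W\alpha+b),\qquad f_b=\Lambda_b-1 .$$
Let $N$ be a large parameter. In Sections 4–6, $o(1)$ denotes a quantity which tends to $0$ when we first take $\limsup_{N\to\infty}$ of its absolute value and then let $w\to\infty$. This is uniform in the reduced residues and in the constant terms of affine maps. All other data are fixed.

**Proposition 4.2.** *Fix finitely many number fields and $m_0\in\mathbb N$. There are a constant $C_0\geq1$ and, for each of these fields and each reduced residue $b$, a function $\nu_b\colon\mathcal O_K\to\mathbb R_{\ge0}$ depending on $w$ and $N$, with the following properties.*

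1. *If $N$ is large in terms of $w$, then $1+\Lambda_b(\alpha)\le C_0\nu_b(\alpha)$ for $\|\alpha\|\le N^2$.*
2. *Let $\theta_r\colon\mathbb Z^t\to\mathcal O_{K_r}$, for $r\in[m]$ with $m\le m_0$, be a system in these fields, with fixed linear parts having pairwise distinct kernels. For fixed $C$, uniformly over convex sets $\Omega\subseteq[-CN,CN]^t$,*
$$\sum_{x\in\mathbb Z^t\cap\Omega}\ \prod_{r\in[m]}\nu_{b_r}(\theta_r(x))=\#(\mathbb Z^t\cap\Omega)+o(1)N^t .$$

*Proof.* Fix a smooth $\chi\colon\mathbb R\to[0,1]$ supported in $[-1,1]$ with $\chi(0)=1$. Put $c_\chi=\int_0^\infty\chi'(x)^2dx$ and $R=N^{1/(10m_0)}$. Define
$$\lambda_b(\alpha)=\frac{\kappa_K\varphi_K(W)\log R}{c_\chi W^n}\Bigl(\sum_{\mathfrak d\mid W\alpha+b}\mu(\mathfrak d)\,\chi\Bigl(\frac{\log N\mathfrak d}{\log R}\Bigr)\Bigr)^2,$$
$$\nu_b(\alpha)=\tfrac12\bigl(1+\lambda_b(\alpha)\bigr)+\Lambda_b(\alpha)\,\mathbf 1\bigl[|N_{K/\mathbb Q}(W\alpha+b)|\le R\bigr].$$
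If $W\alpha+b$ is a prime element of norm greater than $R$, the inner sum equals $1$. This gives (1).

In (2), the last term of $\nu_{b_r}(\theta_r(x))$ is non-zero for only $O(RN^{t-1})$ points $x$, and $\nu_{b_r}\ll R^2\log R$. That term can therefore be ignored, and it suffices to prove (2) with $\lambda$ in place of $\nu$.

Expand the squares. For a tuple $\mathbf d=(\mathfrak d_r,\mathfrak d'_r)_r$ of ideals of norm at most $R$, the conditions $\mathfrak d_r,\mathfrak d'_r\mid W\theta_r(x)+b_r$ have a period at most $R^{2m}$. If $D(\mathbf d)$ is their density, they have $D(\mathbf d)\#(\mathbb Z^t\cap\Omega)+O(R^{2m}N^{t-1})$ solutions in $\Omega$. There are $O(R^{2m})$ tuples, so these errors are negligible.

Write $e^x\chi(x)=\int\hat\chi(\xi)e^{-ix\xi}d\xi$, where $\hat\chi$ decays rapidly. Put $z_r=(1+i\xi_r)/\log R$ and $z'_r=(1+i\xi'_r)/\log R$. Apart from the normalizing factors, the sum of the main terms is $\#(\mathbb Z^t\cap\Omega)$ times
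$$\int_{\mathbb R^{2m}}\prod_pE_p\ \prod_r\hat\chi(\xi_r)\hat\chi(\xi'_r)\,d\xi_r\,d\xi'_r ,\tag{4.1}$$
where $\prod_pE_p$ is the Euler product of
$$\sum_{\mathbf d}D(\mathbf d)\prod_r\mu(\mathfrak d_r)\mu(\mathfrak d_r')(N\mathfrak d_r)^{-z_r}(N\mathfrak d_r')^{-z'_r}.$$
We have $E_p=1$ for $p\le w$, because the $b_r$ are reduced. For $p>w$ with $w$ large, $W$ is invertible modulo $p$, and Lemma 3.1 gives
$$E_p=1-\sum_r\sum_{\mathfrak p\mid p\text{ in }K_r}\bigl(N\mathfrak p^{-1-z_r}+N\mathfrak p^{-1-z'_r}-N\mathfrak p^{-1-z_r-z'_r}\bigr)+O(p^{-2}).$$
The same lemma bounds the series in absolute value by $(\log R)^{O(1)}$. This justifies (4.1) and allows us to restrict to $|\xi_r|,|\xi'_r|\le\sqrt{\log R}$.

Let $\zeta_r$ be $\zeta_{K_r}$ without its factors at primes dividing $W$. In the restricted range, $\zeta_r(1+z)=(1+o(1))\kappa_{K_r}\varphi_{K_r}(W)W^{-n_r}z^{-1}$ for $z\in\{z_r,z'_r,z_r+z_r'\}$. Hence
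$$\prod_pE_p=\bigl(1+O(1/w)\bigr)\prod_r\frac{\zeta_r(1+z_r+z'_r)}{\zeta_r(1+z_r)\zeta_r(1+z'_r)}=(1+o(1))\prod_r\frac{W^{n_r}}{\kappa_{K_r}\varphi_{K_r}(W)}\cdot\frac{z_rz'_r}{z_r+z'_r}.$$
Finally, inserting $(2+i\xi+i\xi')^{-1}=\int_0^\infty e^{-x(2+i\xi+i\xi')}dx$ shows that
$$\iint\hat\chi(\xi)\hat\chi(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'=c_\chi .$$
This integral converges absolutely. So (4.1), multiplied by the normalizing factors, is $1+o(1)$. ∎

## 5. Uniformity of prime elements along most directions

### 5.1. Box norms

Let $G$ be a finite abelian group with its uniform probability measure. Let $Q=(Q_1,\dots,Q_m)$ be a list of finite non-empty multisets in $G$. Put $a_j=h_j-h'_j$, where all the $h_j,h'_j\in Q_j$ are independent and uniform. The *box norm* of $g\colon G\to\mathbb R$ is defined by
$$\|g\|_Q^{2^m}=\mathbb E_{x\in G}\mathbb E_a\prod_{\omega\in\{0,1\}^m}g(x+\omega\cdot a).$$
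It is a seminorm, and it satisfies the Gowers–Cauchy–Schwarz inequality [GT10, Appendix B]:
$$\Bigl|\mathbb E_x\mathbb E_a\prod_\omega g_\omega(x+\omega\cdot a)\Bigr|\le\prod_\omega\|g_\omega\|_Q.\tag{5.1}$$
By Cauchy–Schwarz, replacing an entry $Q_j$ by $G$ does not increase the norm. If all $m$ entries are $G$, we get the Gowers norm $\|\cdot\|_{U^m}$.

A *progression of rank $r$* is a multiset $Q=\{\sum_{l\le r}h_lv_l:|h_l|\le H_l\}$ with integers $h_l$. Its dilate $\delta Q$ is obtained by replacing each $H_l$ by $\delta H_l$.

**Theorem 5.1** (Bessel inequality for box norms [TZ16, Theorem 1.24]). *For $m,r\in\mathbb N$ and $\delta>0$ there is $\delta'\in(0,1]$ with the following property. Let $(Q_{\gamma,j})_{\gamma\in\Gamma,j\in[m]}$ be a finite family of progressions of rank at most $r$ in $G$, and let $|g|\le1$. Then*
$$\mathbb E_{\gamma,\gamma'}\|g\|_{(\delta'Q_{\gamma,j}+\delta'Q_{\gamma',l})_{j,l\in[m]}}\le\delta'\quad\Longrightarrow\quad\mathbb E_\gamma\|g\|_{(Q_{\gamma,j})_{j\in[m]}}\le\delta .$$

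**Setting 5.2.** Let $N$ be a positive integer and $G=\mathcal O_K/5N\mathcal O_K$. Embed $B=\{\alpha\in\mathcal O_K:\|\alpha\|\le N\}$ in $G$. Let $\tilde f_b\colon G\to\mathbb R$ equal $f_b$ on $B$ and $0$ elsewhere. For $u=(u_1,\dots,u_m)\in(\mathcal O_K\setminus\{0\})^m$ and $\rho\in(0,1]$, write $\|\cdot\|_{u,\rho}$ for the box norm with $Q_j=\{hu_j:|h|\le\rho N\}$.

**Definition 5.3.** A finite family $(v_\gamma)_{\gamma\in\Gamma}$ in $\mathcal O_K\setminus\{0\}$ is *$\eta$-spread* if every proper $\mathbb Q$-subspace of $K$ contains $v_\gamma$ for at most $\eta\,\#\Gamma$ indices. A family of $m$-tuples is $\eta$-spread if each of its $m$ coordinate families is.

### 5.2. Bounded functions

**Lemma 5.4.** *There is $s=s(m,n)\ge2$ such that for every $\delta>0$ there is $\eta>0$ with the following property. For every $\eta$-spread family of $m$-tuples $(u_\gamma)$ and every $\rho\in(0,1]$, there is $\tau>0$, independent of $N$, such that*
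$$|g|\le1,\quad\|g\|_{U^s}\le\tau\quad\Longrightarrow\quad\mathbb E_\gamma\|g\|_{u_\gamma,\rho}\le\delta .$$

*Proof.* Take $a$ with $2^a\ge n$, and put $m'=m^{2^a}$ and $s=m'+1$. Apply Theorem 5.1 $a$ times. We obtain $\delta',\rho'\in(0,1]$, depending only on $\delta,m,n$, such that it suffices to prove
$$\mathbb E_{\gamma_1,\dots,\gamma_{2^a}}\|g\|_{(Q_{\mathbf j})_{\mathbf j}}\le\delta',\qquad Q_{\mathbf j}=\Bigl\{\sum_{l\le2^a}h_lu_{\gamma_l,j_l}:|h_l|\le\rho'\rho N\Bigr\}\quad(\mathbf j\in[m]^{2^a}).$$
Call $(\gamma_l)_l$ *good* if $u_{\gamma_1,j_1},\dots,u_{\gamma_n,j_n}$ are linearly independent over $\mathbb Q$ for every $\mathbf j$. Choosing the $\gamma_l$ one at a time shows that at most a proportion $nm^n\eta$ of the tuples are not good. Take $\eta=\delta'/(2nm^n)$.

For a good tuple, the map $(h_1,\dots,h_n)\mapsto\sum_{l\le n}h_lu_{\gamma_l,j_l}\in G$ has bounded fibres on the range in question. So $Q_{\mathbf j}$ has density at most $C$ with respect to the uniform measure on $G$, where $C$ is independent of $N$. By Parseval's identity, the Fourier coefficients of the density of $Q_{\mathbf j}-Q_{\mathbf j}$ have $\ell^1$-norm at most $C$.

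Expand these $m'$ densities in the definition of the box norm. Each resulting term is a Gowers inner product of order $m'$ of modulations of $g$. Gowers norms increase with the order, and the $U^s$-norm is invariant under modulation. Hence
$$\|g\|_{(Q_{\mathbf j})}^{2^{m'}}\le C^{m'}\|g\|_{U^s}^{2^{m'}}.$$
For small $\tau$, the norm is thus at most $\delta'/2$ for every good tuple. ∎

Let $\mathcal F$ be the convex hull of the functions
$$x\mapsto\mathbb E\Bigl(\prod_{j\in[s]}b_j(y)\Bigm|y\in G^s,\ y_1+\dots+y_s=x\Bigr),$$
where $b_j\colon G^s\to[-1,1]$ does not depend on $y_j$. This class, used in [CFZ14], contains $\pm1$ and is invariant under translation. It is also closed under products: write the second variable as $y+z$ with $\sum z_j=0$, and average over $z$ last. Repeated Cauchy–Schwarz gives
$$|\langle g,H\rangle|\le\|g\|_{U^s}\qquad(H\in\mathcal F).\tag{5.2}$$
Conversely, if $|g|\le1$, then $\langle g,H\rangle\ge\|g\|_{U^s}^{2^s}$ for some $H\in\mathcal F$. To see this, fix $y^1$ suitably in $\|g\|_{U^s}^{2^s}=\mathbb E_{y^0,y^1}\prod_\omega g(\sum_jy_j^{\omega_j})$.

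The next lemma is a variant of the boosting argument of [TTV09].

**Lemma 5.5.** *For $\tau\in(0,1)$ there is $A=A(s,\tau)$ such that every $g\colon G\to[-1,1]$ admits $\phi\in A\mathcal F$ with*
$$|\phi|\le2,\qquad\|g-\phi\|_{U^s}\le\tau,\qquad|\langle g-\phi,\phi\rangle|\le\tau .$$

*Proof.* Let $c=(\tau/3)^{2^s}$. Fix a polynomial $P$ within $c^2/10$ of $x\mapsto\max(-1,\min(1,x))$ on $[-3,3]$. Start with $\phi=0$.

If one of the last two conditions fails, then $\langle g-\phi,H\rangle\ge c$ for some $H\in\mathcal F\cup\{\pm\phi/2\}$. Since $|H|\le1$,
$$\|g-\phi-cH\|_2^2\le\|g-\phi\|_2^2-c^2 .$$
Truncating to $[-1,1]$ does not increase the distance to $g$. Replacing $\phi$ by $P(\phi+cH)$ therefore keeps $|\phi|\le2$ and decreases $\|g-\phi\|_2^2$ by at least $c^2/2$. The process stops after at most $2/c^2$ steps. As $\mathcal F$ is closed under products, the final $\phi$ lies in $A\mathcal F$ for some $A=A(s,\tau)$. ∎

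### 5.3. Transference to prime elements

**Proposition 5.6.** *For $K$, $m$ and $\delta>0$ there is $\eta>0$ with the following property. For every $\eta$-spread family of $m$-tuples $(u_\gamma)$, and every $\rho>0$ sufficiently small in terms of the family,*
$$\mathbb E_\gamma\|\tilde f_b\|_{u_\gamma,\rho}^{2^m}\le\delta+o(1).$$

*Proof.* Take $s$ from Lemma 5.4, and apply Proposition 4.2 with $m_0=2^{2m+s}$. Thus $C_0$ depends only on $K$ and $m$. Choose $\delta_1\in(0,1)$ with $2C_0^{2^m}\sqrt{\delta_1}\le\delta$. Let $\eta$, and then $\tau\le\delta_1$, be given by Lemma 5.4 for $\delta_1$. Write $f=\tilde f_b$ and $\|\cdot\|_\gamma=\|\cdot\|_{u_\gamma,\rho}$.

*Global uniformity.* A cube in $G$ with all vertices in $B$ lifts to a cube in $\mathcal O_K$, because a signed sum of four elements of $B$ has norm less than $5N$. So $\|f\|_{U^s}^{2^s}$ is a normalized sum over the $N$-dilate of a fixed convex body. Expand $f=\Lambda_b-1$, and apply Theorem 3.3 to subfamilies of the polynomials $W(x+\omega\cdot a)+b$. The local factors at $p\le w$ cancel the normalization of $\Lambda_b$. The others have product $1+O(1/w)$ by Lemma 3.1. Taking the alternating sum gives
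$$\|f\|_{U^s}=o(1).\tag{5.3}$$

*The majorant.* Let $\nu\colon G\to\mathbb R_{\geq 0}$ equal $\nu_b$ on $B$ and $1$ elsewhere, so that $|f|\le C_0\nu$. Let $Q$ be a list of at most $2m+s$ entries, each of which is $G$ or one of the segments $\{hu_{\gamma,j}:|h|\le\rho N\}$. We claim that
$$\|\nu-1\|_Q=o(1),\qquad\text{and hence}\qquad\|f\|_Q\le C_0+o(1).\tag{5.4}$$
We may assume that all entries are segments, with directions $v_j$. For small $\rho$ there is no wrap-around. The relevant power of the norm is then a normalized sum over the convex set on which all the points $x+\sum_j\omega_j(h_j-h'_j)v_j$ lie in $B$. These maps have distinct kernels, because the map with index $\omega$ involves $h_j$ exactly when $\omega_j=1$. Expanding $\nu_b-1$ and applying Proposition 4.2 proves the claim.

*The averaged dual function.* Let $\mathcal D_\gamma g(x)=\mathbb E_a\prod_{\omega\ne0}g(x+\omega\cdot a)$, with $a$ as in $\|\cdot\|_\gamma$. Put
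$$\Phi=C_0^{1-2^m}\,\mathbb E_\gamma\mathcal D_\gamma f,\qquad\text{so that}\qquad\mathbb E_\gamma\|f\|_\gamma^{2^m}=C_0^{2^m-1}\langle f,\Phi\rangle.\tag{5.5}$$
We have $|\Phi|\le\mathbb E_\gamma\mathcal D_\gamma\nu$. The means of $\mathcal D_\gamma\nu$ and $(\mathcal D_\gamma\nu)^2$ are averages of the type (5.1) for the list $(u_\gamma,u_\gamma)$, with $\nu$ or $1$ at each vertex. By (5.4), both are $1+o(1)$. Thus $\|\mathcal D_\gamma\nu-1\|_2=o(1)$. If $g$ is the truncation of $\Phi$ to $[-1,1]$, it follows that $\|\Phi-g\|_2=o(1)$.

Take $\phi\in A\mathcal F$ for this $g$ from Lemma 5.5. Lemma 5.4, applied to $(g-\phi)/3$, gives $\mathbb E_\gamma\|g-\phi\|_\gamma\le3\delta_1$. By (5.1) and (5.4), $|\langle g-\phi,\Phi\rangle|\le3\delta_1+o(1)$. Since $\|g-\phi\|_2^2=\langle g-\phi,g\rangle-\langle g-\phi,\phi\rangle$, we obtain
$$\|\Phi-\phi\|_2^2\le4\delta_1+o(1).\tag{5.6}$$

*Insertion of the weight.* We next show that
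$$\langle\nu-1,(\Phi-\phi)^2\rangle=o(1).\tag{5.7}$$
There are three kinds of terms.

- The term $\langle\nu-1,\phi^2\rangle$ is $o(1)$ by (5.2) and (5.4), since $\phi^2\in A^2\mathcal F$.
- The term $\langle\nu-1,\mathcal D_\gamma f\cdot\mathcal D_{\gamma'}f\rangle$ is an average of the type (5.1) for the list $(u_\gamma,u_{\gamma'})$. It has $\nu-1$ at the origin and $f$ or $1$ at the other vertices, so it is $o(1)$ by (5.4).
- For $H\in\mathcal F$, (5.1) gives $|\langle\nu-1,H\mathcal D_\gamma f\rangle|\le\|(\nu-1)H\|_\gamma\|f\|_\gamma^{2^m-1}$. Write $\Delta_aH(x)=\prod_\omega H(x+\omega\cdot a)$, which again lies in $\mathcal F$. By (5.2) and Hölder's inequality,
$$\|(\nu-1)H\|_\gamma^{2^m}=\mathbb E_a\langle\Delta_a(\nu-1),\Delta_aH\rangle\le\mathbb E_a\|\Delta_a(\nu-1)\|_{U^s}\le\|\nu-1\|_Q^{2^m},$$
where $Q$ consists of the segments of $u_\gamma$ and $s$ copies of $G$. This is $o(1)$ by (5.4).

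This proves (5.7).

*Conclusion.* By (5.2), (5.3), (5.6) and (5.7),
$$|\langle f,\Phi\rangle|\le A\|f\|_{U^s}+C_0\langle\nu,1\rangle^{1/2}\langle\nu,(\Phi-\phi)^2\rangle^{1/2}\le2C_0\sqrt{\delta_1}+o(1).$$
The proposition now follows from (5.5). ∎

## 6. An axiomatized Hardy–Littlewood formula

Fix $k\ge2$ and number fields $K_1,\dots,K_k$. For a non-nested system, call $z_1,\dots,z_k\in\mathbb Z^t$ *separating vectors* if $\dot\psi_i(z_j)=0$ exactly when $i=j$. They exist because a $\mathbb Q$-vector space is not a finite union of proper subspaces.

**Definition 6.1.** Let $(\Psi^\gamma,\Omega^\gamma)_{\gamma\in\Gamma}$ be a finite family of non-nested systems $\psi_i^\gamma\colon\mathbb Z^t\to\mathcal O_{K_i}$ and convex bodies in $\mathbb R^t$. It is *$(C,\eta)$-regular* if the following hold.

- **(R1)** There are $r_1,\dots,r_k>0$, independent of $\gamma$, with $\|\dot\psi_i^\gamma\|\le r_i$ on $\Omega^\gamma$. The image under $\dot\psi_i^\gamma$ of the uniform probability measure on $\Omega^\gamma$ has density at most $Cr_i^{-n_i}$. Moreover $\#\operatorname{coker}\dot\psi_i^\gamma\le C$.
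- **(R2)** $\prod_p\sigma_{i,p}(\Psi^\gamma)\le C$ for all $i$ and $\gamma$.
- **(R3)** There are separating vectors $z_j^\gamma$ such that $(\dot\psi_i^\gamma(z_j^\gamma))_\gamma$ is $\eta$-spread whenever $i\ne j$.

**Theorem 6.2.** *For $C\geq1$ and $\delta>0$ there is $\eta>0$ such that every $(C,\eta)$-regular family satisfies*
$$\limsup_{T\to\infty}\ \mathbb E_\gamma\Bigl|\mathbb E_{x\in\mathbb Z^t\cap T\Omega^\gamma}\prod_{i\in[k]}\Lambda_{K_i}(\psi_i^\gamma(x))-\mathfrak S(\Psi^\gamma)\Bigr|\le\delta .$$

We first treat one member of the family and omit $\gamma$. Put $u_i=(\dot\psi_i(z_j))_{j\ne i}$. The function $\tilde f_{b_i}$ and its box norm are taken in the field $K_i$, with $N_i=\lceil2r_iN\rceil$ in place of $N$ in Setting 5.2.

**Lemma 6.3** (Generalized von Neumann inequality). *Let $\theta_i$ be affine maps with linear parts $\dot\psi_i$ and constant terms bounded independently of $N$. Let $b_i$ be reduced residues. For sufficiently small $\rho>0$,*
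$$\Bigl|\mathbb E_{y\in\mathbb Z^t\cap N\Omega}\prod_i\Lambda_{b_i}(\theta_i(y))-1\Bigr|\le C_1\sum_i\|\tilde f_{b_i}\|_{u_i,\rho}+O(\rho)+o(1).$$
*Here $C_1$ depends only on $k$, the fields and $C$. The constant in $O(\rho)$ may depend on the family.*

*Proof.* Take $\nu_j=\nu_{b_j}$ from Proposition 4.2 with $m_0=k2^{k-1}$. Use the identity $\prod_i\Lambda_{b_i}-1=\sum_if_{b_i}\prod_{j>i}\Lambda_{b_j}$. After renumbering and dividing by $C_0^k$, it suffices to bound
$$I=\mathbb E_y\,f(\theta_1(y))\prod_{j\ge2}F_j(\theta_j(y)),\qquad f=f_{b_1}/C_0,\quad|f|\le\nu_1,\quad|F_j|\le\nu_j .$$

Let $h_l^0,h_l^1$ $(l\in[k])$ be independent uniform integers in $[-\rho N_1,\rho N_1]$. For $\omega\in\{0,1\}^k$, put
$$\theta_j^\omega=\theta_j\Bigl(y+\sum_lh_l^{\omega_l}z_l\Bigr).$$
Among the $h$-variables, this map involves exactly the $h_l^{\omega_l}$ with $l\ne j$. So there are $k2^{k-1}$ different maps, and their kernels are distinct. By Proposition 4.2, any product of the $\nu_j(\theta_j^\omega)$ without repetition has mean $1+o(1)$.

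For $d\in[k]$, let $E_d$ be the set of $\omega$ supported in $\{2,\dots,d\}$. Put
$$V_d=\prod_{j=2}^d\ \prod_{\omega\in E_d,\ \omega_j=0}\nu_j(\theta_j^\omega),\qquad I_d=\mathbb E_{y,h}\,V_d\prod_{\omega\in E_d}\Bigl(f(\theta_1^\omega)\prod_{j>d}F_j(\theta_j^\omega)\Bigr).$$
Translating $N\Omega$ by $\sum_lh_l^0z_l$ changes it by $O(\rho N^t)$ lattice points. Applying Proposition 4.2 to the two bodies and to their intersection gives $I=I_1+O(\rho)+o(1)$.

The factors $F_{d+1}(\theta_{d+1}^\omega)$ in $I_d$ do not depend on $h_{d+1}^0$. Bound them by $\nu_{d+1}(\theta_{d+1}^\omega)$ and apply Cauchy–Schwarz with this weight. This doubles $h_{d+1}$ and gives $|I_d|^2\le(1+o(1))I_{d+1}$.

In $I_k$, the factors $f(\theta_1^\omega)$ do not depend on $h_1^0$. So the square of the error made in replacing $V_k$ by $1$ is at most
$$\Bigl(\mathbb E\prod_{\omega\in E_k}\nu_1(\theta_1^\omega)\Bigr)\cdot\mathbb E\Bigl(\prod_{\omega\in E_k}\nu_1(\theta_1^\omega)\,\bigl(\mathbb E_{h_1^0}V_k-1\bigr)^2\Bigr)=o(1).$$

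For small $\rho$ and large $N$, all the points $\theta_1^\omega$ have norm at most $N_1$. Therefore $I_k=\mathbb E_y\,\Xi(\theta_1(y))+o(1)$, where
$$\Xi(\alpha)=\mathbb E_h\prod_{\omega\in E_k}C_0^{-1}\tilde f_{b_1}\Bigl(\alpha+\sum_{l\ge2}h_l^{\omega_l}\dot\psi_1(z_l)\Bigr)\qquad(\alpha\in G).$$
The function $\Xi$ is non-negative, being an average of squares. By (R1) and lattice point counting in the slices of $N\Omega$, each fibre of $\theta_1$ contains at most a proportion $2C^2(r_1N)^{-n_1}$ of $\mathbb Z^t\cap N\Omega$. Since $\#G\le(11r_1N)^{n_1}$,
$$I_k\le2\cdot11^{n_1}C^2\,\|\tilde f_{b_1}\|_{u_1,\rho}^{2^{k-1}}+o(1).$$
Combining these estimates proves the lemma. ∎

*Proof of Theorem 6.2.* Fix $\gamma$, and let $S_\gamma(T)$ be the inner average in the theorem. Put $N=T/W$, and write $x=x_0+Wy$ with $x_0\in\mathbb Z^t\cap[0,W)^t$. Then $\psi_i(x)=W\theta_i(y)+b_i(x_0)$, where $b_i(x_0)$ has coordinates in $[0,W)$.

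If some $b_i(x_0)$ is not reduced, a prime value $\psi_i(x)$ must divide $W$. This happens for $O_w(T^{t-1})$ points, whose contribution is negligible. Replacing the range of $y$ by $N\Omega$ also changes only $O_w(T^{t-1})$ points. With $g=\prod_{p\le w}g_p$, we get
$$S_\gamma(T)=\mathbb E_{x_0}\,g(x_0)\,\mathbb E_{y\in\mathbb Z^t\cap N\Omega}\prod_i\Lambda_{b_i(x_0)}(\theta_i(y))+o(1).$$
Now $\mathbb E_{x_0}g(x_0)=\prod_{p\le w}\beta_p=\mathfrak S(\Psi^\gamma)+o(1)$. Lemma 6.3 therefore gives
$$|S_\gamma(T)-\mathfrak S(\Psi^\gamma)|\le C_1\sum_i\mathbb E_{x_0}\,g(x_0)\|\tilde f_{b_i(x_0)}\|_{u_i^\gamma,\rho}+O(\rho)+o(1).$$

The $i$-th average equals $\mathbb E_b\,D_i(b)\|\tilde f_b\|_{u_i^\gamma,\rho}$, where $b$ runs over the reduced residues of $K_i$ and
$$D_i(b)=\varphi_{K_i}(W)\,\mathbb E_{x_0}\,g(x_0)\mathbf 1[b_i(x_0)=b].$$
By the Chinese remainder theorem and (R2), $\mathbb E_bD_i(b)^2=\prod_{p\le w}\sigma_{i,p}\le C+o(1)$. Apply Cauchy–Schwarz in $b$, average over $\gamma$, and apply Hölder's inequality. For large $w$,
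$$\mathbb E_\gamma|S_\gamma(T)-\mathfrak S(\Psi^\gamma)|\le C_1\sqrt{2C}\sum_i\Bigl(\mathbb E_b\mathbb E_\gamma\|\tilde f_b\|_{u_i^\gamma,\rho}^{2^{k-1}}\Bigr)^{1/2^{k-1}}+O(\rho)+o(1).$$
The functions $\tilde f_b$ do not depend on $\gamma$, because the radii $r_i$ do not. By (R3) and Proposition 5.6, the first term on the right is at most $\delta+o(1)$ once $\eta$ is small in terms of $k$, the fields, $C$ and $\delta$. Let $T\to\infty$, then $w\to\infty$, and finally $\rho\to0$. ∎

## 7. Averaging over units and over auxiliary primes

### 7.1. Proofs of Theorem A and Theorem 1.4

*Proof of Theorem A.* Write $\dot\psi_i(\alpha,y)=a_i\cdot\alpha+s_i\cdot y$, where $a_i\in\mathcal O_K^e\setminus\{0\}$. The cokernels are finite. If $\ker\dot\psi_j\subseteq\ker\dot\psi_i$, then $\dot\psi_i$ is the composite of $\dot\psi_j$ with a $\mathbb Q$-linear endomorphism of $K$. Setting $y=0$ shows that this endomorphism is $K$-linear, so independence forces $i=j$. Hence $\Psi$ is non-nested.

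Consider the family $(\varepsilon^{-j}\Psi,\Omega_j)_{j\in[J]}$. Multiplication by a unit changes none of $\Lambda_K$, $\beta_p$, $\sigma_{i,p}$ or the order of a cokernel. By Lemma 3.2, (R2) holds with a constant independent of $J$.

For $(\varepsilon^j\alpha,y)\in\Omega_j$, we have
$$\varepsilon^{-j}\dot\psi_i(\varepsilon^j\alpha,y)=a_i\cdot\alpha+\varepsilon^{-j}s_i\cdot y .$$
The second summand is bounded independently of $j$, by the choice of $\ell_j$. For $\alpha$ uniform in $\Omega$, the first summand is bounded and has a bounded density. So (R1) also holds with a constant independent of $J$.

Fix separating vectors for $\Psi$, and let $v=\dot\psi_i(z_l)$ with $i\ne l$. Every proper subspace of $K$ lies in a hyperplane $\operatorname{Tr}(c\,\cdot)=0$ with $c\ne0$. Suppose that $\operatorname{Tr}(cv\varepsilon^{-j})=0$ for $j=j_0,j_0+d,\dots,j_0+(n-1)d$, where $d\geq1$. The elements $1,\varepsilon^{-d},\dots,\varepsilon^{-(n-1)d}$ form a basis of $K$, so $cv=0$, which is impossible. By Szemerédi's theorem [Sze75], the family $(v\varepsilon^{-j})_{j\in[J]}$ is therefore $\eta_J$-spread with $\eta_J\to0$. This is (R3), and Theorem 6.2 completes the proof. ∎

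*Proof of Theorem 1.4.* A proper subfield of $K$ has as many infinite places as $K$ only if $K$ is CM. So the units of each proper subfield span a proper subspace of $\mathcal O_K^\times\otimes\mathbb Q$. There are finitely many subfields, and we choose a unit $\varepsilon$ outside all these subspaces. Then $\mathbb Q(\varepsilon^j)=K$ for all $j\ge1$.

Admissibility gives $\mathfrak S(\Psi)>0$. Apply Theorem A with $e=r=1$ and a fixed large $J$. For every large $T$, some $j\le J$ has average at least $\mathfrak S(\Psi)/2$. Hence there are $\gg T^{n+1}(\log T)^{-k}$ points $(\alpha,d)$ of size $O(T)$, with $d\ge0$, at which every $\psi_i$ is a prime element.

There are $O(T^{n/2})$ prime ideals of degree at least $2$ and norm $O(T^n)$. Each has $O((\log T)^n)$ generators of size $O(T)$, so these ideals account for a negligible number of the points. Any fixed hypersurface contains $O(T^n)$ of the points. This applies in particular to $d=0$ and to $N_{K/\mathbb Q}(\psi_i)^2=N_{K/\mathbb Q}(\psi_l)^2$ for $i\neq l$. The latter equation is non-trivial, as one sees along the vector $z_l$. The theorem follows. ∎

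### 7.2. Proof of Theorem B

Let $M$ be large. Implied constants may depend on $\Psi$ and $\Omega$, but not on $M$ or $\mathbf l$. By the prime ideal theorem for ideal classes, $\#\mathcal P(M)\asymp(M/\log M)^k$.

For $\mathbf l\in\mathcal P(M)$, put $q_i=N\mathfrak l_i$ and $q=\prod_iq_i$. After multiplying by units, we may assume that all conjugates of $\varpi_i$ have size $\asymp M^{1/n_i}$ (see [KMMSY, Section 4]). The condition $\psi_i(x)\in\mathfrak a_i\mathfrak l_i$ is one non-trivial congruence modulo $q_i$. Thus $Z_{\mathbf l}=x_{\mathbf l}+Z^0_{\mathbf l}$ for a lattice $Z_{\mathbf l}^0\supseteq q\mathbb Z^t$ of index $q$. Define
$$\psi_i^{\mathbf l}(x)=\psi_i(x_{\mathbf l}+x)/\varpi_i\in\mathcal O_{K_i}\qquad(x\in Z_{\mathbf l}^0).$$
We identify $Z^0_{\mathbf l}$ with $\mathbb Z^t$ by choosing a basis, and check Definition 6.1 for the family $(\Psi^{\mathbf l},\Omega)$. Translating the region by $x_{\mathbf l}$ has no effect as $T\to\infty$. Fix separating vectors $z_j$ for $\Psi$.

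*Condition (R1).* We may take $r_i\asymp M^{-1/n_i}$. Division by $\varpi_i$ multiplies densities by $|N_{K_i/\mathbb Q}(\varpi_i)|\asymp M$, so the density bound holds.

For $j\ne i$ we have $\dot\psi_j(z_i)\notin\mathfrak a_j\mathfrak l_j$. Adding a multiple of $z_i$ to $x$ can therefore arrange the congruences modulo all the $q_j$ with $j\ne i$, without changing $\dot\psi_i(x)$. Hence $\dot\psi_i(Z_{\mathbf l}^0)=\dot\psi_i(\mathbb Z^t)\cap\mathfrak a_i\mathfrak l_i$, and $\#\operatorname{coker}\dot\psi_i^{\mathbf l}$ divides $\#\operatorname{coker}\dot\psi_i$.

*Condition (R2).* If $p\nmid q$, then $Z^0_{\mathbf l}/pZ^0_{\mathbf l}\cong(\mathbb Z/p\mathbb Z)^t$, and multiplication by $\varpi_i$ identifies $\mathcal O_{K_i}/p\mathcal O_{K_i}$ with $\mathfrak a_i/p\mathfrak a_i$. So $\Psi^{\mathbf l}$ and $\Psi$ have the same $\beta_p$ and $\sigma_{i,p}$.

If $p\mid q$, then each $\dot\psi_i^{\mathbf l}$ is onto modulo $p$. This gives $\beta_p=1+O(1/M)$ and $\sigma_{i,p}\le1+O(1/M)$. By Lemmas 3.1 and 3.2, (R2) holds uniformly, and $\mathfrak S(\Psi^{\mathbf l})=\mathfrak S(\Psi)+O(1/M)$.

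*Condition (R3).* Use the separating vectors $qz_j$. The directions are $q\dot\psi_i(z_j)/\varpi_i$. If such a direction lies in a given hyperplane, then $\varpi_i$ is a zero of the polynomial
$$\alpha\mapsto\operatorname{Tr}\bigl(c\,N_{K_i/\mathbb Q}(\alpha)/\alpha\bigr),$$
for some $c\ne0$ independent of $\mathbf l$. This polynomial is non-zero and has degree $n_i-1$. It has $O(M^{1-1/n_i})$ zeros of size $O(M^{1/n_i})$. Since $\varpi_i$ determines $\mathfrak l_i$, the family is $O(M^{-1/n_i}\log M)$-spread.

The family is thus $(C,\eta_M)$-regular with $C$ fixed and $\eta_M\to0$. Theorem 6.2 gives the result. ∎

## 8. Products of norm forms and the Brauer–Manin obstruction

We prove Theorem C by the reciprocity argument used in [HSW14]. The only addition is the choice of the auxiliary primes.

**Setting 8.1.** Let $m=[L:F]$, and let $\chi\colon\operatorname{Gal}(L/F)\to\mathbb Q/\mathbb Z$ be a faithful character. Let $\chi_i$ be its restriction to $K_i$, viewed as an idèle class character. Put $P_i=N_{K_i/F}\circ\psi_i$ and $\mathcal A_i=(\chi,P_i(x))\in\operatorname{Br}U$. For a place $v$ of $F$ and $x\in F_v^t$ with $P_i(x)\ne0$, local class field theory gives
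$$\operatorname{inv}_v(\chi,P_i(x))=\sum_{v'\mid v}\chi_{i,v'}(\psi_i(x)).\tag{8.1}$$

*Proof of Theorem C.* Take a point of $X(\mathbb A_F)^{\mathrm{Br}}$ and a finite set $S_0$ of places at which it is to be approximated. Enlarge $S_0$ so that it contains the infinite places and so that, for $v\notin S_0$:

- $L/F$ is unramified at $v$, and $c$ is a unit at $v$;
- each $\psi_i(\mathcal O_v^t)$ is integral;
- some $x\in\mathcal O_v^t$ makes all the $P_i(x)$ units.

Move the local points slightly so that they lie in $U$. This can be done without changing the values of the finitely many classes in $\langle\mathcal A_1,\dots,\mathcal A_k\rangle\cap\operatorname{Br}X$. Harari's formal lemma [Har94, Corollaire 2.6.1] then provides a finite set $S\supseteq S_0$ and points $(x_v,y_v)\in U(F_v)$ for $v\in S$, equal to the given ones on $S_0$, with
$$\sum_{v\in S}\operatorname{inv}_v(\chi,P_i(x_v))=0\qquad(i\in[k]).\tag{8.2}$$
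For $\mu\in F^\times$, the automorphism $(x,y)\mapsto(\mu^mx,\mu^{\sum_i[K_i:F]}y)$ of $U$ preserves each $\mathcal A_i$. So we may assume that $x_v$ and $\psi_i(x_v)$ are integral for finite $v\in S$.

*The system.* For $v\in S$, choose a small neighbourhood $\mathcal U_v$ of $x_v$. We require that on $\mathcal U_v$ each $\psi_i(x)/\psi_i(x_v)$ is an $m$-th power in $(K_i\otimes_FF_v)^\times$, and a unit if $v$ is finite. Choose $x_0\in\mathcal O_F^t$ and an ideal $\mathfrak m$, divisible exactly by the finite places of $S$, such that $x_0+\mathfrak m\mathcal O_v^t\subseteq\mathcal U_v$ for finite $v\in S$. Let $\Omega$ be a ball in $\prod_{v\mid\infty}\mathcal U_v$.

Let $a_i$ be the idèle of $K_i$ with components $\psi_i(x_v)$ above $S$ and $1$ elsewhere, and let $\mathfrak a_i$ be its ideal. The maps $x\mapsto\psi_i(x_0+x)\in\mathfrak a_i$ form a non-nested system on the lattice $\mathfrak m\mathcal O_F^t$. By the choice of $S_0$ and the Chinese remainder theorem, all its local factors are positive.

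*The auxiliary primes.* By (8.1) and (8.2), $\chi_i(a_i)=0$. Consider the compositum of $LK_i$ with the Hilbert class field of $K_i$. Suppose that the Frobenius element of a prime $\mathfrak l_i$ in this compositum is the Artin symbol of $a_i^{-1}$. Then $\mathfrak a_i\mathfrak l_i$ is principal, and $\mathfrak l_i$ splits completely in $LK_i$. By the Chebotarev density theorem, tuples of such primes make up a proportion of $\mathcal P(M)$ which is bounded below as $M\to\infty$.

Apply Theorem B with $M$ large, and then with $T=T_0^m$ for a large integer $T_0\equiv1\pmod{\mathfrak m}$. We obtain such a tuple and a point $x\in(x_0+\mathfrak m\mathcal O_F^t)\cap T\Omega$ with
$$\psi_i(x)\mathcal O_{K_i}=\mathfrak a_i\mathfrak l_i\mathfrak p_i\qquad(i\in[k]),$$
where $\mathfrak p_i$ is prime. Neither $\mathfrak l_i$ nor $\mathfrak p_i$ lies above $S$, and $x/T\in\mathcal U_v$ for all $v\in S$.

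*Reciprocity.* Since $T$ is an $m$-th power, the values $\chi_{i,v'}(\psi_i(x))$ at the places above $S$ add up to $\chi_i(a_i)=0$. The value at $\mathfrak l_i$ is zero because $\mathfrak l_i$ splits. At all remaining places except $\mathfrak p_i$, the value is zero because $\chi_i$ is unramified and $\psi_i(x)$ is a unit. By global reciprocity, the value at $\mathfrak p_i$ is zero too.

By (8.1), $c\prod_iP_i(x/T)$ is a local norm from $L$ at every $v\notin S$. For $v\in S$, the implicit function theorem shows that the fibre of $U$ over $x/T$ has an $F_v$-point close to $(x_v,y_v)$, provided that $\mathcal U_v$ is small. By the Hasse norm theorem, this fibre has an $F$-point. It is therefore isomorphic to the norm-one torus of $L/F$, which satisfies weak approximation by Hilbert's Theorem 90. This yields a point of $U(F)$ close to $(x_v,y_v)$ for all $v\in S$. ∎
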